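\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\Ad{\mathop{\rm Ad}\nolimits}\def\ad{\mathop{\rm ad}\nolimits}
\def\GL{{\rm GL}}\def\SU{{\rm SU}}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fe{\mathfrak e}\def\ff{\mathfrak f}
\def\fg{\mathfrak g}\def\fj{\mathfrak i}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\fq{\mathfrak q}\def\ft{\mathfrak t}\def\fu{\mathfrak u}\def\fz{\mathfrak z}
\def\gl{\mathfrak{gl}}
\def\sem{{\rm ss}}\def\nil{{\rm nil}}

\begin{document}

\title{On the Surjectivity of the Power Maps and the Exponential Map of a Connected Lie Group}
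\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected Lie group with Lie algebra $\fg$, and let $k\geq 2$. We prove that the $k$-th power map of $G$ is surjective if and only if, for every $X\in\fg$, the number of connected components of the centraliser of $X$ in $G$ is finite and coprime to $k$. In particular, the exponential map is surjective if and only if all these centralisers are connected. The same statements hold for the stabilisers in the coadjoint representation. We also show that the criterion in terms of nilpotent elements, known for algebraic and for splittable groups, is valid for every connected Lie group. The results are applied to describe the set of $k$ for which the power map is surjective, and to the power maps of radicals.
\end{abstract}

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\fg$. For $k\in\N$ let $P_k$ be the power map $x\mapsto x^k$. The group $G$ is called {\it exponential} if $\exp:\fg\to G$ is surjective; by a theorem of McCrudden \cite{Mc} this happens exactly when every $P_k$ is surjective. A Lie group, connected or not, is called {\it weakly exponential} if its exponential map has dense image. For connected groups the density of the images of $\exp$ and $P_k$ is well understood (\cite{HM}, \cite{N}, \cite{BM}). The problem of deciding when the maps are surjective goes back to Engel and Study; see \cite{DH} for a survey.

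For solvable groups the problem was solved by W\"ustner \cite{W1} for $\exp$ and by Chatterjee \cite{C1} for $P_k$. Dani \cite{D} and Dani and Mandal \cite{DM} refined these results to criteria for individual cosets. For real algebraic groups, Djokovi\'c and Nguyen \cite{DN} showed that exponentiality amounts to weak exponentiality of the centralisers of unipotent elements, and the analogue for $P_k$ is due to Chatterjee \cite{C2} and Mandal \cite{Ma}. W\"ustner \cite{W2} proved the corresponding criterion for $\exp$ for semisimple and, more generally, splittable Lie groups, in which Jordan decomposition is available. For arbitrary connected Lie groups, as far as we know, no criterion has been obtained (cf.\ the introductions of \cite{W3} and \cite{D}). A conjectured criterion in terms of minimal parabolic subgroups was disproved in \cite{Dj}.

In this paper we treat the general case. For $X\in\fg$ let $Z_G(X)=\{x\in G\mid \Ad(x)X=X\}$, and for $\xi\in\fg^*$ let $G_\xi$ be the stabiliser of $\xi$ under the coadjoint action. Our main result is the following.

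\begin{theorem}\label{T1}
Let $G$ be a connected Lie group and $k\geq 2$. The following are equivalent:

i) $P_k:G\to G$ is surjective;

ii) for every $X\in\fg$, the number of connected components of $Z_G(X)$ is finite and coprime to $k$;

iii) for every $\xi\in\fg^*$, the number of connected components of $G_\xi$ is finite and coprime to $k$;

iv) for every $X\in\fg$ with $\ad X$ nilpotent, $P_k(Z_G(X))$ is dense in $Z_G(X)$.
\end{theorem}

For the exponential map this takes the following form.

\begin{theorem}\label{T2}
For a connected Lie group $G$ the following are equivalent:

i) $G$ is exponential;

ii) $Z_G(X)$ is connected for every $X\in\fg$;

iii) $G_\xi$ is connected for every $\xi\in\fg^*$;

iv) $Z_G(X)$ is weakly exponential for every $X\in\fg$ with $\ad X$ nilpotent.
\end{theorem}

The equivalence of (i) and (iv) removes the hypotheses of algebraicity and splittability from the results recalled above. (Under those hypotheses (ii) is close to (iv), in view of the Cartan subgroup criteria of \cite{N} and \cite{BM}.) It is classical that coadjoint stabilisers are connected in compact connected groups and in simply connected exponential solvable groups. Theorem~\ref{T2} shows that this property characterises exponentiality in general.

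\begin{corollary}\label{orbits}
A simply connected Lie group is exponential if and only if all its adjoint orbits are simply connected, and also if and only if all its coadjoint orbits are simply connected.
\end{corollary}

The next corollary describes the set of $k$ for which $P_k$ is surjective; for real algebraic groups compare \cite{C2}.

\begin{corollary}\label{dichotomy}
Let $G$ be a connected Lie group such that $P_k$ is surjective for some $k\geq2$. Then there exists $d\in\N$ such that, for all $l\in\N$, $P_l$ is surjective if and only if $(l,d)=1$, and such that $x^d\in\exp\fg$ for all $x\in G$.
\end{corollary}

We also extend the theorem of \cite{D} on radicals to each individual power map. In \cite{DM} this was done under a restriction on $k$.

\begin{corollary}\label{radical}
Let $G$ be a connected Lie group with radical $R$. Suppose that $G/R$ has a unipotent one-parameter subgroup whose centraliser contains no compact subgroup of positive dimension. If $P_k$ is surjective on $G$, then it is surjective on $R$.
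\end{corollary}

Example~\ref{SU} shows that the conclusion can fail when $G/R=\SU(n,1)$, $n\geq4$, a case left open in \cite{D}.

The main difficulty in Theorem~\ref{T1} is that the unipotent part of an element of $G$ is generated by a nilpotent element $Y$ of an algebraic hull of $\fg$, and $Y$ need not lie in $\fg$. The existence of roots is governed by the centraliser of $Y$, about which conditions (ii)--(iv) say nothing directly. Nor can $G$ be replaced by its splittable hull (Example~\ref{hull}). We show that there is nevertheless an element of $\fg$, and also one of $\fg^*$, whose stabiliser has the same reductive part as the centraliser of $Y$. We do not construct this element. Its existence comes from counting pairs in two ways, as in the classical proof that a finite linear group has equally many orbits on a finite vector space and on its dual (Brauer's permutation lemma). We carry out the count in the Grothendieck ring of varieties, and detect real points by the virtual Poincar\'e polynomial of McCrory and Parusi\'nski \cite{MP}.

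The counting argument is given in \S\,2. In \S\,3 we express surjectivity and density of power maps in terms of the orders of certain semisimple elements modulo tori. Theorem~\ref{T1} is proved in \S\,4, and Theorem~\ref{T2} and Corollaries~\ref{orbits} and~\ref{dichotomy} in \S\,5. Radicals are discussed in \S\,6.

\section{Results for linear actions of algebraic groups}

Let $V$ be a finite-dimensional vector space over a field $K$ of characteristic $0$. We use the standard theory of algebraic groups and algebraic Lie algebras as in \cite{Bo}. A subalgebra of $\gl(V)$ is called {\it completely reducible} if it acts completely reducibly on $V$, and {\it toral} if in addition it is abelian. For an algebraic subalgebra $\fq$, let $\fu(\fq)$ be the Lie algebra of the unipotent radical. By a {\it Levi factor} of $\fq$ we mean a maximal completely reducible subalgebra $\ff$. It is algebraic, and $\fq=\ff\oplus\fu(\fq)$. Superscripts denote invariants: $E^{\sigma,\fe}$ is the set of elements of $E$ fixed by the group element $\sigma$ and annihilated by the subalgebra $\fe$. We recall two facts.

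\smallskip
(A) If $\ft$ is a maximal toral subalgebra of $\fq$, then $\fq^\ft=\ft\oplus\fu(\fq^\ft)$, and $\fu(\fq^\ft)$ is the set of nilpotent elements of $\fq^\ft$.

\smallskip
(B) Let $\sigma\in\GL(V)$ be a semisimple element normalising $\fq$ and a Levi factor $\ff$ of $\fq$. A toral subalgebra of $\ff^\sigma$ is maximal toral in $\fq^\sigma$ if and only if it is so in $\ff^\sigma$. (Project to $\fq/\fu(\fq)\cong\ff$.)

\smallskip
We shall use Mostow's theorem \cite[Theorem 7.1]{Mo}: in a linear algebraic group over $K$, connected or not, every reductive subgroup is contained in a reductive complement of the unipotent radical $U$, and any two such complements are conjugate under $U$.

\begin{lemma}\label{levi}
Let $\fq$ be algebraic, $\fu=\fu(\fq)$, and let $\sigma\in\GL(V)$ be a semisimple element normalising $\fq$. Let $\fe$ be a $\sigma$-stable completely reducible subalgebra of $\fq$. Then $\fq$ has a $\sigma$-stable Levi factor $\ff$ containing $\fe$. The variety $\Lambda(\fq,\fe)$ of all such Levi factors is the orbit of $\ff$ under $\exp\fu^{\sigma,\fe}$, and is an affine space of dimension $\dim\fu^{\sigma,\fe}-\dim\fu^{\sigma,\ff}$.
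\end{lemma}

\begin{proof}
For a $\sigma$-stable subalgebra $\fa$, let $\langle\sigma,\fa\rangle$ be the smallest algebraic group which contains $\sigma$ and whose Lie algebra contains $\fa$. As $\sigma$ is semisimple, $\langle\sigma,\fe\rangle$ is reductive and the unipotent radical of $\langle\sigma,\fq\rangle$ is $U=\exp\fu$. If $F$ is a reductive complement of $U$ containing $\langle\sigma,\fe\rangle$, then $\fq\cap{\rm Lie}(F)\in\Lambda(\fq,\fe)$. Every $\ff\in\Lambda(\fq,\fe)$ arises in this way, by Mostow's theorem applied to $\langle\sigma,\ff\rangle$.

Suppose that $F$ and $uFu^{-1}$, with $u\in U$, both contain $\langle\sigma,\fe\rangle$. For $x\in\langle\sigma,\fe\rangle$ the elements $x$ and $u^{-1}xu$ lie in $F$ and agree modulo $U$, so they are equal. Hence $u\in\exp\fu^{\sigma,\fe}$. For the same reason an element of $U$ normalising $\ff$ centralises it. Thus $\Lambda(\fq,\fe)\cong\exp\fu^{\sigma,\fe}/\exp\fu^{\sigma,\ff}$. A quotient of a unipotent group in characteristic $0$ is an affine space.
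\end{proof}

Let $K_0({\rm Var}_K)$ be the Grothendieck ring of $K$-varieties. It is generated by their isomorphism classes, with the relations $[A]=[B]+[A\setminus B]$ for $B$ closed in $A$. Every constructible subset of a $K$-variety has a class in this ring. We write $\mathbb L$ for the class of the affine line.

\begin{lemma}\label{K0}
Let $A$ and $B$ be constructible subsets of $K$-varieties.

i) Suppose that $A$ and $B$ are given morphisms to a $K$-variety $S$, and that for every field extension $K'$ of $K$ and every $y\in S(K')$ the fibres satisfy $[A_y]=[B_y]$ in $K_0({\rm Var}_{K'})$. Then $[A]=[B]$.

ii) If $K=\R$ and $[A]=[B]$, then $A(\R)$ is nonempty if and only if $B(\R)$ is nonempty.
\end{lemma}

\begin{proof}
i) This is standard (cf.\ \cite[Lemma 1.1.8]{CL}). We may take $S$ irreducible. The equality at the generic point follows from finitely many defining relations, and these extend over a dense open subset of $S$. One concludes by noetherian induction.

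ii) By \cite{MP} there is a homomorphism $\beta:K_0({\rm Var}_\R)\to\Z[t]$ such that, for a variety $A$, $\beta(A)$ is zero if $A(\R)$ is empty and has positive leading coefficient otherwise. By additivity this holds also for constructible sets.
\end{proof}

For a vector $p$ in a module over a Lie algebra $\fm$, we write $\fm_p=\{Z\in\fm\mid Zp=0\}$.

\begin{proposition}\label{count}
Let $M\subset\GL(V)$ be a connected algebraic group over $\R$ with (real) Lie algebra $\fm$, and let $\sigma\in M(\R)$ be semisimple. Let $\fj$ be a subspace of $\fm$ containing $[\fm,\fm]$, let $C$ be a coset of $\fj$ in $\fm$, and let $E$ be either of the $M$-modules $\fj$ and $\fj^*$. For a $\sigma$-stable subalgebra $\ff$ of $\fm$ the following are equivalent:

a) $\ff$ is a Levi factor of $\fm_Z$ for some $Z\in C^\sigma$;

b) $\ff$ is a Levi factor of $\fm_v$ for some $v\in E^\sigma$ such that $\fm_v\cap C\neq\emptyset$.
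\end{proposition}

\begin{proof}
Let $K$ be any field containing $\R$, and extend scalars to $K$. For a $\sigma$-stable completely reducible subalgebra $\fe$ of $\fm_K$ put
\begin{align*}
\mathcal P_\fe&=\{(Z,v)\in C^{\sigma,\fe}\times E^{\sigma,\fe}\mid Zv=0\},\\
A_\fe&=\{(Z,v)\in\mathcal P_\fe\mid \fe\hbox{ is a Levi factor of }\fm_Z\},\\
B_\fe&=\{(Z,v)\in\mathcal P_\fe\mid \fe\hbox{ is a Levi factor of }\fm_v\}.
\end{align*}
The relation ``$\fe$ is a Levi factor of $\fm_p$'' between a point $\fe$ of a Grassmannian and a vector $p$ is unaffected by field extension, and over algebraically closed fields it is first order. By Chevalley's theorem it is constructible, and hence so are all the sets considered in this proof. We shall show that $[A_\fe]=[B_\fe]$.

\smallskip
{\it Step 1: the fibres of $\mathcal P_\fe$.} The group $\langle\sigma,\fe\rangle$ is reductive, and it acts trivially on $\fm/\fj$. Hence, for a $\sigma$-stable subalgebra $\fq\supset\fe$, the spaces $\fq^{\sigma,\fe}$ and $\fq$ have the same image in $\fm/\fj$. Denote the dimension of this image by $c(\fq)$, and put
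$$n(\fq,\fe)=\dim(\fq\cap\fj)^{\sigma,\fe}=\dim\fq^{\sigma,\fe}-c(\fq).$$
The fibre of $\mathcal P_\fe$ over $v\in E^{\sigma,\fe}$ is $\fm_v^{\sigma,\fe}\cap C$. It is empty if $\fm_v\cap C=\emptyset$, and otherwise it is an affine space of dimension $n(\fm_v,\fe)$. The fibre over $Z\in C^{\sigma,\fe}$ is the kernel of $Z$ on $E^{\sigma,\fe}$. Now $E^{\sigma,\fe}$ is $\fj^{\sigma,\fe}$ or its dual, and an endomorphism and its transpose have the same rank. So this fibre is a vector space of dimension $n(\fm_Z,\fe)$.

\smallskip
{\it Step 2: two expressions for $[\mathcal P_\fe]$.} Let $\widetilde A_\fe$ be the set of quadruples $(\ff,w,Z,v)$, where $\ff$ is a $\sigma$-stable completely reducible subalgebra containing $\fe$, $w\in[\ff,\ff]^{\sigma,\fe}$, and $(Z,v)\in A_\ff$. Define $\widetilde B_\fe$ similarly, with $B_\ff$ in place of $A_\ff$. We claim that
\begin{equation}\label{two}
[\widetilde A_\fe]=[\mathcal P_\fe]=[\widetilde B_\fe].
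\end{equation}
Let $Z$ be a point of $C^{\sigma,\fe}$ over an extension of $K$, and put $\fq=\fm_Z$, $\fu=\fu(\fq)$. The fibre of $\widetilde A_\fe$ over $Z$ maps to $\Lambda(\fq,\fe)$. By Step 1, its fibre over $\ff$ is an affine space of dimension $\dim[\ff,\ff]^{\sigma,\fe}+n(\fq,\ff)$. By Lemma~\ref{levi} this number does not depend on $\ff\in\Lambda(\fq,\fe)$. Since $\ff$ is the direct sum of its centre and $[\ff,\ff]$, we have $\dim[\ff,\ff]^{\sigma,\fe}=\dim\ff^{\sigma,\fe}-\dim\ff^{\sigma,\ff}$. By Lemmas~\ref{levi} and~\ref{K0}(i), the class of the fibre of $\widetilde A_\fe$ over $Z$ is therefore $\mathbb L^r$, where
\begin{align*}
r&=(\dim\fu^{\sigma,\fe}-\dim\fu^{\sigma,\ff})+(\dim\ff^{\sigma,\fe}-\dim\ff^{\sigma,\ff})+(\dim\fq^{\sigma,\ff}-c(\fq))\\
&=\dim\fq^{\sigma,\fe}-c(\fq)=n(\fq,\fe).
\end{align*}
This is also the class of the fibre of $\mathcal P_\fe$ over $Z$, so Lemma~\ref{K0}(i) gives the first equality in (\ref{two}). For the second we project to $v\in E^{\sigma,\fe}$. If $\fm_v\cap C=\emptyset$ both fibres are empty, and otherwise the same computation applies with $\fq=\fm_v$.

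\smallskip
{\it Step 3: induction.} We prove that $[A_\fe]=[B_\fe]$ by descending induction on $\dim\fe$, for all $K$ simultaneously. Since $[\fe,\fe]^{\sigma,\fe}=0$, the parts of $\widetilde A_\fe$ and $\widetilde B_\fe$ on which $\ff=\fe$ are $A_\fe$ and $B_\fe$. Project the remaining parts to the coordinates $(\ff,w)$. Over each point the two fibres are either both empty, or are $A_\ff$ and $B_\ff$ with $\dim\ff>\dim\fe$. By the induction hypothesis and Lemma~\ref{K0}(i), the remaining parts have the same class. Subtracting this class from (\ref{two}) gives $[A_\fe]=[B_\fe]$.

\smallskip
Finally let $K=\R$ and let $\ff$ be as in the proposition; we may assume it is completely reducible. By Step 1, (a) says that $A_\ff(\R)\neq\emptyset$ and (b) says that $B_\ff(\R)\neq\emptyset$. These are equivalent by Lemma~\ref{K0}(ii).
\end{proof}

\section{Roots of elements and Cartan pairs}

Let $G$ be a connected Lie group and $k\geq2$. By Ado's theorem we may regard $\fg$ as a subalgebra of some $\gl(V)$. Let $\fm$ be its algebraic hull, $M$ the corresponding connected algebraic group, and $\fz$ the centre of $\fm$. Then $[\fm,\fm]=[\fg,\fg]$. Let $\chi:\fm\to W=\fm/\fg$ be the quotient map, and $\widetilde M$ the simply connected group with Lie algebra $\fm$. The map $\chi$ integrates to a homomorphism of $\widetilde M$ onto the vector group $W$, also denoted by $\chi$, whose kernel is the universal cover $\widetilde G$ of $G$. Write $G=\widetilde G/\Gamma$. The elements of $\Gamma$ centralise $\fg$, and hence its hull $\fm$. Thus $H=\widetilde M/\Gamma$ is a connected Lie group with Lie algebra $\fm$, and
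$$G=\ker(\chi:H\to W).$$
In this section and the next, $\exp$ is the exponential map of $H$.

For $Z\in\fm$, the Jordan decomposition $Z=Z_\sem+Z_\nil$ is taken in $\gl(V)$. We call $s\in H$ {\it semisimple} if $\Ad s$ is semisimple. Then $\Ad s=\Ad\sigma$ for a semisimple $\sigma\in M(\R)$, so the results of \S\,2 apply with $s$ in place of $\sigma$. The group $H$ acts trivially on $\fz$ and on $W$. We shall often use two consequences of this. If a completely reducible family of operators from $\Ad H$ and $\ad\fm$ leaves $Z$ invariant modulo $\fz$, then it leaves $Z$ invariant. If it preserves a subspace of $\fm$, then that subspace and its invariants have the same image under $\chi$.

By a {\it point} we mean an element $p$ of $\fm$ or of $\fg^*$. Its stabiliser $H_p$ has the algebraic Lie algebra $\fm_p\supset\fz$. We put $G_p=G\cap H_p$, so that $G_X=Z_G(X)$ for $X\in\fg$.

\begin{lemma}\label{jordan}
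i) Every $x\in H_p$ can be written as $s\exp Y$, with $s\in H_p$ semisimple and $Y\in\fm_p^s$ nilpotent.

ii) If $y^k=s\exp Y$, with $s$ semisimple and $Y\in\fm^s$ nilpotent, then $\Ad(y)Y=Y$ and $(y\exp(-Y/k))^k=s$.
\end{lemma}

\begin{proof}
i) Lift $x$ to $\widetilde M$, let $Y$ be the logarithm of the unipotent part of its image in $M(\R)$, and put $s=x\exp(-Y)$.

ii) Write $y=r\exp Y'$ as in (i), with $p=0$. Comparing the unipotent parts of $\Ad(y^k)$ we get $Y-kY'\in\fz$. Since $\Ad y$ fixes $Y'$ and $\fz$, it fixes $Y$. The second assertion follows.
\end{proof}

\begin{definition}
A {\it Cartan pair at $p$} is a pair $(s,\ft)$, where $s\in H_p$ is semisimple and $\ft$ is a maximal toral subalgebra of $\fm_p^s$. We write $T=\exp(\ft+\fz)$. The {\it order} of the pair is the least $j\geq1$ with $s^j\in T$, or $\infty$ if there is none. The pair is {\it prime to $k$} if its order is finite and coprime to $k$, and it is {\it admissible} if $\chi(s)\in\chi(\fm_p)$.
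\end{definition}

The order does not depend on $p$. If $s'\in sT$, then $\fm_p^{s',\ft}=\fm_p^{s,\ft}$, so $(s',\ft)$ is again a Cartan pair at $p$, of the same order. Similarly, if $r\in H_p$ centralises $\ft$ and $r^k\in sT$, then $(r,\ft)$ is a Cartan pair at $p$. If $(s,\ft)$ is a Cartan pair at $Z\in\fm$, then $Z_\sem\in\ft$ by maximality, and it follows that $(s,\ft)$ is also a Cartan pair at $Z_\nil$.

Let $(s,\ft)$ be a Cartan pair at $p$, and write $\fm_p^{s,\ft}=\ft\oplus\fn$ as in (A). Then
\begin{equation}\label{chi}
\chi(\fm_p)=\chi(\ft)+\chi(\fn),\quad\hbox{and}\quad\chi(N)\in\chi(\fn)\ \hbox{ for all nilpotent }N\in\fm_p^{s}.
\end{equation}
Indeed, the first assertion follows by taking invariants. For the second, $N$ lies in $[\fm,\fm]+\fu$, where $\fu=\fu(\fm_p^s)$, and $\chi(\fu)=\chi(\fu^\ft)\subset\chi(\fn)$.

\begin{lemma}\label{root}
Let $(s,\ft)$ be a Cartan pair at $p$ of finite order $j$, and write $s^j=\exp jB$ with $B\in\ft+\fz$. Suppose that $Z\in\fm_p^s$ commutes with $B$ and $\chi(Z)=-\chi(s)$. Then $x=s\exp Z$ satisfies $x^j\in\exp(\fm_p\cap\fg)$, and $x\in P_k(G_p)$ if $(j,k)=1$.
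\end{lemma}

\begin{proof}
We have $\chi(B)=\chi(s)$, so $B+Z\in\fm_p\cap\fg$. The element $a=s\exp(-B)$ lies in $G_p$, centralises $B+Z$, and satisfies $a^j=e$. Also $x=a\exp(B+Z)$. This gives the first assertion. If $kl\equiv1\pmod j$, then $a^l\exp((B+Z)/k)$ is a $k$-th root of $x$.
\end{proof}

The next two lemmas give a way of proving that a pair is prime to $k$. Let $(s,\ft)$ be a Cartan pair at $p$ and let $\ft'$ be a subspace of $\ft$ containing $\ft\cap[\fm,\fm]$. We say that $s$ is {\it $\ft'$-regular} if every element of $\ad\ft'$ acts as a scalar on each eigenspace of $\Ad s$ in $\fm_\C$.

\begin{lemma}\label{regular}
i) The set of $S\in\ft'$ such that $s\exp S$ is $\ft'$-regular is open and dense in $\ft'$.

ii) If $s$ is $\ft'$-regular, then $\ft'$ centralises $\fm_p^s$, and $\ft$ is a Levi factor of $\fm_p^s$.

iii) If $s$ is $\ft'$-regular and $s\in P_k(H_p)$, then $s=r^k$ for some $r\in H_p$ which centralises $\ft$.
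\end{lemma}

\begin{proof}
i) Decompose $\fm_\C$ into joint eigenspaces for $\Ad s$ and $\ad\ft'$, with eigenvalues $(\mu,\alpha)$. Then $s\exp S$ is $\ft'$-regular if and only if $\mu e^{\alpha(S)}\neq\mu'e^{\alpha'(S)}$ whenever $\alpha\neq\alpha'$. This is an open dense condition.

ii) The space $\fm^s$ contains $\ft'$, so the scalars by which $\ad\ft'$ acts on it are zero. Let $\ff$ be a Levi factor of $\fm_p^s$ containing $\ft$. Then $\ft\cap[\ff,\ff]$ is a Cartan subalgebra of the semisimple algebra $[\ff,\ff]$. It is contained in $\ft'$, and so is central. Hence $[\ff,\ff]=0$ and $\ff=\ft$.

iii) Let $r\in H_p$ with $r^k=s$. Then $r$ is semisimple and normalises $\fm_p^s$, so by Lemma~\ref{levi} it normalises a Levi factor of $\fm_p^s$. We conjugate $r$ by a suitable element of $\exp\fu(\fm_p^s)$, which does not change $r^k$, and may then assume that $r$ normalises $\ft$. Since $\Ad r$ preserves the eigenspaces of $\Ad s$, it commutes with $\ad\ft'$. Thus it fixes $\ft'$ pointwise modulo $\fz$, and hence pointwise. It also acts trivially on $\ft/\ft'$, because $(\Ad r-1)\ft\subset\ft\cap[\fm,\fm]$. Being semisimple, it is trivial on $\ft$.
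\end{proof}

\begin{lemma}\label{chain}
Let $(s,\ft)$ be a Cartan pair at $p$. Suppose that there are elements $s=s_0,s_1,s_2,\dots$ of $H_p$, all centralising $\ft$, such that $s_{i+1}^k\in s_iT$ for all $i$. Then $(s,\ft)$ is prime to $k$.
\end{lemma}

\begin{proof}
The groups generated by $s_i$ and $T$ form an increasing sequence of abelian groups consisting of semisimple elements. Let $\Delta$ be their union, and let $A$ be the Zariski closure of $\Ad\Delta$. This is a diagonalisable group, contained in the image under $\Ad$ of the stabiliser of $p$ in $M$. So every element of the Lie algebra of $A(\R)$ has the form $\ad S$ with $S\in\fm_p$ semisimple. As $\ad S$ commutes with $\Ad s$ and $\ad\ft$, we get $S\in\fm_p^{s,\ft}$, and hence $S\in\ft$. Therefore $A(\R)^0\subset\Ad T$.

Since $A(\R)$ has finitely many components, $\Delta\cap Z(H)T$ has finite index in $\Delta$. The group $Z(H)/Z(H)^0$ is finitely generated, being a discrete central subgroup of a connected Lie group, and $Z(H)^0\subset T$. Thus $\Delta/T$ is a finitely generated abelian group. In it $sT$ is a $k^i$-th power for every $i$. As $k\geq2$, the order of $sT$ is finite and coprime to $k$.
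\end{proof}

\begin{proposition}\label{onto}
The map $P_k:G\to G$ is surjective if and only if the following holds:
\begin{itemize}
\item[$(*)$] for every $Z\in\fm$, every Cartan pair $(s,\ft)$ at $Z$ with $\chi(s)=-\chi(Z)$ is prime to $k$.
\end{itemize}
If the orders of all these pairs divide $d$, then $x^d\in\exp\fg$ for all $x\in G$.
\end{proposition}

\begin{proof}
Let $x\in G$. Write $x=s\exp Y$ as in Lemma~\ref{jordan}, and choose a Cartan pair $(s,\ft)$ at $Y$. We have $\chi(s)=-\chi(Y)$, and $Y$ commutes with $\ft+\fz$. So Lemma~\ref{root} gives the ``if'' part and the last assertion.

Now suppose that $P_k$ is surjective, and let $Z$ and $(s,\ft)$ be as in $(*)$. Replacing $s$ by $s\exp Z_\sem$ and $Z$ by $Y=Z_\nil$, we may assume that $Z=Y$ is nilpotent. Put $\ft'=\ft\cap\fg$. We construct a sequence as in Lemma~\ref{chain}, with $\chi(s_i)=-k^{-i}\chi(Y)$. Given $s_i$, choose $S\in\ft'$ such that $s'=s_i\exp S$ is $\ft'$-regular. The element $s'\exp(k^{-i}Y)$ lies in $G$, so it has a $k$-th root. By Lemma~\ref{jordan}(ii), $s'\in P_k(H_Y)$. By Lemma~\ref{regular}(iii) there is $s_{i+1}\in H_Y$, centralising $\ft$, with $s_{i+1}^k=s'$. Then $\chi(s_{i+1})=\chi(s_i)/k$, as required. Lemma~\ref{chain} now gives $(*)$.
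\end{proof}

We write $\pi_0(L)$ for the component group of a Lie group $L$. The group $\Ad(H_p)$ has finite index in the group of real points of an algebraic group, so it has finitely many components. Hence the image of $Z(H)$ is a finitely generated central subgroup of finite index in $\pi_0(H_p)$. Also $G\cap H_p^0$ is connected, because the quotient of $H_p^0$ by it is the vector group $\chi(\fm_p)$. Thus $\pi_0(G_p)$ is a subgroup of $\pi_0(H_p)$.

\begin{proposition}\label{dense}
For a point $p$, the set $P_k(G_p)$ is dense in $G_p$ if and only if every admissible Cartan pair at $p$ is prime to $k$. In this case $\pi_0(G_p)$ is finite, of order coprime to $k$. If all admissible Cartan pairs at $p$ have order $1$, then $G_p$ is weakly exponential.
\end{proposition}

\begin{proof}
Put $\fq=\fm_p$. Suppose first that all admissible pairs at $p$ are prime to $k$. Let $x=s\exp Y\in G_p$, written as in Lemma~\ref{jordan}. Every Cartan pair $(s,\ft)$ at $p$ with this $s$ is admissible, and if its order is $j$ then $x^j\in H_p^0$. So every element of $\pi_0(G_p)$ has finite order coprime to $k$. By the remarks above, $\pi_0(G_p)$ is then finite, of order coprime to $k$.

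To prove density, consider the affine space $\mathcal A=Y+(\fq^s\cap\fg)$. We have $s\exp Z\in G_p$ for all $Z\in\mathcal A$. Choose $Z\in\mathcal A$ such that the generalised kernel $\fq^{s,Z_\sem}$ of $\ad Z$ on $\fq^s$ has the least possible dimension. Such $Z$ are dense in $\mathcal A$. Let $\ft$ be a maximal toral subalgebra of $\fq^s$ containing $Z_\sem$, let $j$ be the order of $(s,\ft)$, and write $s^j=\exp jB$ with $B\in\ft+\fz$. By (\ref{chi}) there are $N_0,N_1\in\fn$ with $\chi(N_0)=\chi(Y)$ and $\chi(N_1)=\chi(Z_\nil)$. As $\chi(B)=\chi(s)=-\chi(Y)$, the elements
$$Z_\sem+N_1+\lambda(B+N_0),\qquad\lambda\in\R,$$
lie in $\mathcal A$. The generalised kernel of such an element on $\fq^s$ is the kernel of $\ad(Z_\sem+\lambda B)$, and for generic $\lambda$ this is $\fq^{s,Z_\sem,B}$. By minimality $B$ centralises $\fq^{s,Z_\sem}$, and in particular $[B,Z]=0$. By Lemma~\ref{root}, $s\exp Z\in P_k(G_p)$, and if $j=1$ it is exponential in $G_p$. Letting $Z$ tend to $Y$ we get both density assertions.

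Conversely, suppose that $P_k(G_p)$ is dense, and let $(s,\ft)$ be admissible. It suffices to find $r\in H_p$, centralising $\ft$, with $r^k\in sT$. For then $(r,\ft)$ is again an admissible Cartan pair, and we can repeat the construction and apply Lemma~\ref{chain}.

Put $\ft'=\{S\in\ft\mid\chi(S)\in\chi(\fn)\}$. By (\ref{chi}) and Lemma~\ref{regular}(i), after multiplying $s$ by an element of $\exp\ft$ we may assume that $\chi(s)\in\chi(\fn)$ and that $s$ is $\ft'$-regular. Then $\fb=\fq^s$ equals $\ft\oplus\fu$, where $\fu=\fu(\fb)\supset\fn$. Choose $N_0\in\fn$ such that $x=s\exp N_0\in G_p$. The Lie algebra of $G_p$ is
$$\fq\cap\fg=(\fb\cap\fg)\oplus(\Ad s-1)\fq,$$
and $\Ad x-1$ is invertible on the second summand. Hence the map
$$G_p\times(\fb\cap\fg)\to G_p,\qquad(h,Z)\mapsto h\,x\exp(Z)\,h^{-1},$$
is a submersion at $(e,0)$. As $P_k(G_p)$ is dense and invariant under conjugation, there are arbitrarily small $Z\in\fb\cap\fg$ with $x\exp Z\in P_k(G_p)$. Write
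$$x\exp Z=s\exp(S)\exp(N),$$
with $S\in\ft$ small and $N\in\fu$. Applying $\chi$ and using (\ref{chi}) we get $S\in\ft'$. So $S$ commutes with $N$, by Lemma~\ref{regular}(ii), and $s'=s\exp S$ is $\ft'$-regular when $Z$ is small enough. By Lemma~\ref{jordan}(ii), $s'\in P_k(H_p)$, and Lemma~\ref{regular}(iii) provides the required $r$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We keep the notation of \S\,3. By Proposition~\ref{onto}, condition (i) of the theorem is equivalent to $(*)$.

\medskip
\noindent{\it $(*)$ implies (ii), (iii) and (iv).} Let $E$ be $\fg$ or $\fg^*$, let $v\in E$, and let $(s,\ft)$ be an admissible Cartan pair at $v$. By Lemma~\ref{levi}, $\fm_v$ has an $s$-stable Levi factor $\ff$ containing $\ft$. We apply Proposition~\ref{count} with $\fj=\fg$ and
\begin{equation}\label{coset}
C=\{Z\in\fm\mid\chi(Z)=-\chi(s)\}.
\end{equation}
By admissibility $C$ meets $\fm_v$. So there is $Z\in C^s$ such that $\ff$ is a Levi factor of $\fm_Z$. By (B), $(s,\ft)$ is a Cartan pair at $Z$, and by $(*)$ it is prime to $k$. Proposition~\ref{dense} now shows that $\pi_0(G_v)$ is finite, of order coprime to $k$, and that $P_k(G_v)$ is dense in $G_v$.

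\medskip
For the converse implications, let $(s,\ft)$ be a Cartan pair at $Z\in\fm$ with $\chi(s)=-\chi(Z)$, and let $\ff$ be an $s$-stable Levi factor of $\fm_Z$ containing $\ft$. We have to show that $(s,\ft)$ is prime to $k$.

\medskip
\noindent{\it (iv) implies $(*)$.} Apply Proposition~\ref{count} with $E=\fj=[\fm,\fm]$ and the coset $Z+\fj$. We obtain $X\in\fj^s$ such that $\ff$ is a Levi factor of $\fm_X$ and $\fm_X$ meets $Z+\fj$. By (B), $(s,\ft)$ is a Cartan pair at $X$, and hence at $X_\nil$. It is admissible there, because $\chi(s)=-\chi(Z)\in\chi(\fm_X)$ and $\fm_X\subset\fm_{X_\nil}$. The subalgebra $\fj=[\fg,\fg]$ is algebraic, so $X_\nil$ lies in $\fg$, and $\ad X_\nil$ is nilpotent. By (iv) and Proposition~\ref{dense}, the pair $(s,\ft)$ is prime to $k$.

\medskip
\noindent{\it Each of (ii) and (iii) implies $(*)$.} Let $E=\fg$ in the first case and $E=\fg^*$ in the second. We begin by moving $Z$ so as to make the Levi factor toral. Put $\ft_0=\ft\cap[\ff,\ff]$. Then $\ft$ is the sum of $\ft_0$ and a central subspace of $\ff$, so $\ff^{\ft_0}=\ff^\ft$. Denote this subalgebra by $\hat\ft$. It is completely reducible and $s$-stable. Since $\ff^s$ is completely reducible, with maximal toral subalgebra $\ft$, we have $\hat\ft^{\,s}=\ft$, and this is central in $\hat\ft$. Hence $s$ fixes no nonzero vector of the semisimple algebra $[\hat\ft,\hat\ft]$. By a theorem of Borel and Mostow \cite[\S\,4]{BoM}, a semisimple automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector. So $\hat\ft$ is toral.

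For generic $S\in\ft_0$ the centraliser of $Z_\sem+S$ in $\fm$ is $\fm^{Z_\sem,\ft_0}$. For such $S$,
$$\fm_{Z+S}=\fm_Z^{\ft_0}=\hat\ft\oplus\fu(\fm_Z)^{\ft_0},$$
and $\hat\ft$ is a Levi factor of this algebra. Moreover $Z+S\in C^s$, where $C$ is the coset (\ref{coset}). By Proposition~\ref{count}, with $\fj=\fg$, there is $v\in E^s$ such that
$$\fm_v=\hat\ft\oplus\fu,\quad\hbox{where }\fu=\fu(\fm_v),\quad\hbox{and}\quad\fm_v\cap C\neq\emptyset.$$

Let $j$ be the order of $\pi_0(G_v)$. By hypothesis it is finite and coprime to $k$. Choose $Z'\in\fm_v^s\cap C$. Then $s\exp Z'\in G_v$, so $s^j\exp jZ'\in G_v^0$, and hence $s^j\in H_v^0$. Thus
$$s^j=\exp(S')\exp(N),\qquad S'\in\hat\ft,\quad N\in\fu.$$
Since $s$ normalises $\hat\ft$, so does $\exp N$. The latter acts trivially on $\fm_v/\fu$, so it centralises $\hat\ft$. Therefore $e^{\ad S'}e^{\ad N}$ is the Jordan decomposition of the semisimple operator $\Ad(s^j)$, and $N\in\fz$. So $s^j=\exp B$ with $B\in\hat\ft+\fz$. Now put
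$$B'=\sum_{i=0}^{j-1}\Ad(s^i)B.$$
Since $\Ad(s^j)B=B$, the element $B'$ lies in $(\hat\ft+\fz)^s=\ft+\fz$. As $\hat\ft+\fz$ is abelian, $\exp B'=s^{j^2}$. Hence
\begin{equation}\label{square}
\hbox{the order of $(s,\ft)$ divides }|\pi_0(G_v)|^2.
\end{equation}
In particular $(s,\ft)$ is prime to $k$. This completes the proof of the theorem. \qed

\section{Power maps and exponentiality}

\noindent{\it Proof of Theorem~\ref{T2}}: Each of the four conditions implies the corresponding condition of Theorem~\ref{T1} for every $k\geq2$. Conversely, suppose that the equivalent conditions of Theorem~\ref{T1} hold for every $k\geq2$. Then all the groups $Z_G(X)$ and $G_\xi$ are connected. Also, the Cartan pairs in $(*)$, and by Proposition~\ref{dense} the admissible Cartan pairs at any $X\in\fg$ with $\ad X$ nilpotent, are prime to every $k$. So they have order $1$. By Propositions~\ref{onto} and~\ref{dense}, $G$ is exponential and these $Z_G(X)$ are weakly exponential. \qed

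\medskip
\noindent{\it Proof of Corollary~\ref{orbits}}: When $G$ is simply connected, the fundamental group of the orbit $G/G_v$ is isomorphic to $\pi_0(G_v)$. \qed

\medskip
\noindent{\it Proof of Corollary~\ref{dichotomy}}: By Theorem~\ref{T1} the groups $\pi_0(G_X)$, $X\in\fg$, are finite. We show that their orders are bounded. The group $\Ad H$ is semialgebraic, and so is the set $\mathcal S=\{(X,h)\in\fg\times\Ad H\mid hX=X\}$. By Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}, $\fg$ is a finite union of connected semialgebraic sets over each of which $\mathcal S\to\fg$ is a topologically trivial fibration. Pull $\mathcal S$ back along the covering $H/Z(H)^0\to\Ad H$. Over each of these sets we obtain a locally trivial fibration, with fibres the groups $H_X/Z(H)^0$ and with continuous fibrewise multiplication. Hence the groups $\pi_0(H_X)$ fall into finitely many isomorphism classes. Each has a finitely generated abelian subgroup of finite index, so the orders of its finite subgroups are bounded. As $\pi_0(G_X)\subset\pi_0(H_X)$, our assertion follows.

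Let $d$ be the square of the least common multiple of the orders of the groups $\pi_0(G_X)$. By Theorem~\ref{T1}, $P_l$ is surjective if and only if $(l,d)=1$. By (\ref{square}) and Proposition~\ref{onto}, $x^d\in\exp\fg$ for all $x\in G$. \qed

\medskip
The following example illustrates the criterion for a group which is not splittable. It also shows that the theorems cannot be obtained by applying the splittable case to the hull $H$.

\begin{example}\label{hull}
Let $H=(\R^2\times\SU(2))\ltimes(\C^2\oplus\C^2)$, with the action
$$(t,t',\sigma)(v_1,v_2)=\big(e^{it}\sigma(v_1+t'v_2),\,e^{it}\sigma v_2\big),$$
and let $G$ be the subgroup defined by $t=t'$. The Lie algebra of $H$ is the algebraic hull of $\fg$, for the natural affine action on $\C^2\oplus\C^2$. The elements $X\in\fg$ with $\ad X$ nilpotent are the vectors $(v_1,v_2)$.

Suppose that $(t,t,\sigma)$ fixes $(v_1,v_2)$. If $v_2\neq0$, taking the inner product of the first coordinate with $v_2$ gives $t=0$, and then $\sigma=1$. If $v_2=0\neq v_1$, each $t$ determines exactly one $\sigma$. So in all cases $Z_G(X)$ is connected, and its quotient by its radical is compact. Such a group is weakly exponential \cite{HM}. By Theorem~\ref{T2}, $G$ is exponential.

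On the other hand, if $v_1$ and $v_2$ are linearly independent, then $(t,t',\sigma)$ fixes $(v_1,v_2)$ exactly when $t'=0$ and $e^{it}\sigma=1$. This forces $t\in\pi\Z$. The centraliser in $H$ thus has infinitely many components, and $P_k$ is not surjective on $H$ for any $k\geq2$.
\end{example}

\section{Power maps of radicals}

We recall the following result \cite[Corollary 1.5]{DM}. Let $R$ be the radical of a connected Lie group $G$ on which $P_k$ is surjective. If $G/R$ has a unipotent one-parameter subgroup whose centraliser has no nontrivial element of order dividing $k$, then $P_k$ is surjective on $R$.

\medskip
\noindent{\it Proof of Corollary~\ref{radical}}: We may assume $k\geq2$. Let $S=G/R$, and let $\{\exp tX\}$ be a one-parameter subgroup as in the hypothesis; its centraliser is $Z_S(X)$. Since $P_k$ is surjective on $S$, Theorem~\ref{T1} shows that $\pi_0(Z_S(X))$ has finite order coprime to $k$. So an element of $Z_S(X)$ of order dividing $k$ lies in $Z_S(X)^0$. The maximal compact subgroups of $Z_S(X)^0$ are connected, and hence trivial by hypothesis. Therefore the element is trivial, and the result recalled above applies. \qed

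\medskip
In \cite{D} the question is raised whether the radical of an exponential group $G$ is exponential when $G/R$ does not satisfy the hypothesis of Corollary~\ref{radical}, and $\SU(n,1)$ is mentioned as an instance. For $n\geq4$ the answer is negative.

\begin{example}\label{SU}
Let $n\geq4$ and $G=(\R\times\SU(n,1))\ltimes\C^{n+1}$, where $(t,\sigma)$ acts as $g=e^{it}\sigma$. The radical is $R=\R\ltimes\C^{n+1}$, and $G/R=\SU(n,1)$. For $k\geq2$ and $v\neq0$, the element $(2\pi,v)$ has no $k$-th root in $R$. We check directly that $G$ is exponential.

Let $x=((t,\sigma),v)\in G$. By the classification of elements of ${\rm U}(n,1)$ as elliptic, loxodromic or parabolic, there is a $g$-invariant orthogonal decomposition $\C^{n+1}=E_0\oplus E_1$ with the following properties. The space $E_1$ is positive definite, $\dim E_0\leq3$, and $g|_{E_0}$ has a logarithm in the unitary Lie algebra of $E_0$ with no nonzero eigenvalue in $2\pi i\Z$. Conjugating $x$ by a translation, we may assume that the $E_1$-component of $v$ is fixed by $g$. As $\dim E_1\geq2$, there is an eigenline $\ell\subset E_1$ of $g$ orthogonal to $v$.

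Choose a logarithm $A$ of $g$ in the Lie algebra of ${\rm U}(n,1)$ which preserves $\ell$ and has no nonzero eigenvalue in $2\pi i\Z$ on $\ell^\perp$. Changing its eigenvalue on $\ell$ by a multiple of $2\pi i$, we can arrange that ${\rm tr}\,A=i(n+1)t$. Then $(t,\sigma)=\exp(t,A-it)$. The operator $\sum_{j\geq0}A^j/(j+1)!$ is invertible on $\ell^\perp$, so it maps some $w$ to $v$. Then $x=\exp((t,A-it),w)$.
\end{example}

\end{document}
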